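\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{\bf Uniform convergence to the Barenblatt profile and the pointwise Darcy law for entropy solutions of the damped compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
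\maketitle

\noindent{\bf Abstract:}
We prove that every bounded entropy solution of the one-dimensional isentropic Euler equations with damping $\alpha(1+t)^{-\nu}$ and compactly supported initial density converges to the Barenblatt solution in the supremum norm, in the self-similar scaling. This holds for all $\gamma>1$ and $0\le\nu<1$. The data may be large and discontinuous and may contain interior vacuum. Away from the edges of the gas, vacuum disappears in finite time, the velocity obeys Darcy's law pointwise, and the relative error of the density decays uniformly with the optimal exponent $\min\{\frac{1+\nu}{\gamma+1},1-\nu\}$. The main step is a local theorem, valid also without damping: an entropy solution that is close in $L^2$ to a non-vacuum constant state is close to it in $L^\infty$. No bound on the variation, trace property or lower bound on the density is assumed.

\section{Introduction}
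We consider a finite mass of isentropic gas moving on the line under friction:
\begin{equation}\label{euler}
\left\{\begin{array}{l}
\rho_t+(\rho u)_x=0,\\
(\rho u)_t+(\rho u^2+p(\rho))_x=-a(t)\rho u,\qquad a(t)=\alpha(1+t)^{-\nu},
\end{array}\right.
\end{equation}
with
\begin{equation}\label{data}
(\rho,u)(x,0)=(\rho_0,u_0)(x),\qquad \rho_0\ge0,\qquad \int\rho_0\,dx=M>0 .
\end{equation}
Here $p(\rho)=\kappa\rho^\gamma$, $\kappa=\frac{(\gamma-1)^2}{4\gamma}$, $\gamma>1$, $\alpha>0$ and $0\le\nu<1$. Neglecting inertia gives a porous medium equation and Darcy's law,
\begin{equation}\label{pme}
a(t)\bar\rho_t=p(\bar\rho)_{xx},\qquad a(t)\bar\rho\bar u=-p(\bar\rho)_x .
\end{equation}
After rescaling, finite-mass solutions of \eqref{pme} converge to the Barenblatt solution in $L^1$ and also uniformly \cite{VAZ}. One expects the same of \eqref{euler}.

For $\nu=0$ and small smooth solutions without vacuum, Darcy's law was justified by Hsiao and Liu \cite{HSI} and by Nishihara \cite{NIS}. Liu \cite{LIU} found explicit finite-mass solutions that are asymptotic to the Barenblatt solution, and asked whether general solutions behave in the same way. For large entropy solutions, convergence in integral norms was proved by Huang, Marcati and Pan \cite{HMP}, Huang, Pan and Wang \cite{HPW}, and Geng and Huang \cite{GH}.

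The case $0<\nu<1$ was treated by Geng, Huang and Wu \cite{GHW} and by Cui, Yin and Zhu \cite{CYZ}. Luo and Xiao \cite{LX} covered all $\gamma>1$ and $0\le\nu<1$, with the estimate
$$
\|(\rho-\bar\rho)(\cdot,t)\|_{L^1}\le C_\epsilon(1+t)^{-\frac{\gamma}{2(\gamma+1)}\min\{\frac{1+\nu}{\gamma+1},\,1-\nu\}+\epsilon}.
$$

Pointwise convergence has been obtained for small smooth perturbations of the Barenblatt solution. For $\nu=0$, Luo and Zeng \cite{LZ} proved that the densities at corresponding particles differ by $O((1+t)^{-2/(\gamma+1)})$. See Pan \cite{PAN} for time-dependent damping and Zeng \cite{ZEN} for several dimensions. These proofs use estimates of high derivatives, which are unavailable once shocks form.

For entropy solutions, uniform convergence requires a pointwise \emph{lower} bound for the density. Convex entropies and invariant regions bound $\rho^{(\gamma-1)/2}\pm u$ only from above, and integral estimates do not exclude thin cavities. The theory of Glimm and Lax \cite{GL} concerns particular solutions whose data have small oscillation. For general entropy solutions with $\gamma=3$, Golding \cite{GOL} proved one-sided estimates by De Giorgi's method. The regularity theory of Ancona, Marconi and Talamini \cite{AMT} for the same exponent assumes a positive lower bound for the density.

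In this paper we prove such a lower bound. For every $\gamma>1$, an entropy solution that is close to a non-vacuum state in $L^2$ is close to it in $L^\infty$ (Theorem~\ref{local}). We deduce uniform convergence to the Barenblatt solution for arbitrary bounded, compactly supported data. In the interior of the gas we obtain the optimal rate and the pointwise Darcy law (Theorem~\ref{main}).

Section~2 states the results and describes the proof. Section~3 contains a maximum principle and a substitute for backward characteristics. Section~4 proves the local theorem, and Section~5 the large-time result.

\section{Preliminaries and main result}
The letters $C,c$ denote positive constants, and $A\asymp B$ means $cB\le A\le CB$. We set
$$
\theta=\frac{\gamma-1}2,\quad \lambda=\frac{1-\theta}{2\theta},\quad N=\frac1{\gamma-1},\quad \beta=\frac{1+\nu}{\gamma+1},\quad \sigma=\rho^\theta,\quad m=\rho u,
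$$
with $u=0$ in vacuum. The weak entropies of Lions, Perthame and Tadmor \cite{LPT} are the functions $\rho\langle g\rangle$, where, for a function $g$ of $\xi$,
$$
\langle g\rangle=\int_{-1}^1g(u+z\sigma)(1-z^2)^\lambda dz\Big/\int_{-1}^1(1-z^2)^\lambda dz .
$$

\begin{definition}
Let $\Omega\subset\R^2$ be open and $f\in L^\infty(\Omega)$. A pair $(\rho,u)\in L^\infty(\Omega)$ with $\rho\ge0$ is an \emph{entropy solution with force $f$} if, for every convex $g\in C^2(\R)$,
\begin{equation}\label{ent}
\partial_t\big(\rho\langle g\rangle\big)+\partial_x\big(\rho\langle(\theta\xi+(1-\theta)u)g\rangle\big)\le\rho f\langle g'\rangle
\end{equation}
in the sense of distributions. It is an entropy solution of \eqref{euler}--\eqref{data} if $\Omega=\R\times(0,\infty)$, $f=-a(t)u$, and $(\rho,m)$ attains the data weakly.
\end{definition}

The choices $g=\pm1,\pm\xi$ give the balance laws, and we take $(\rho,m)$ weakly continuous in time. This is the class of the compensated compactness theory \cite{LPS}, and it contains the solutions considered in \cite{LX}.

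Let $\bar n(y)=(1-y^2)_+^N$ and $M_0=\int\bar n\,dy$. The Barenblatt solution of \eqref{pme} with mass $M$ is
$$
\bar\rho=\frac{M}{M_0R(t)}\,\bar n\Big(\frac x{R(t)}\Big),\qquad \bar u=\frac{R'(t)}{R(t)}x,\qquad
R(t)^{\gamma+1}=\frac{\theta}{\alpha\beta}\Big(\frac M{M_0}\Big)^{\gamma-1}(1+t)^{1+\nu}.
$$
Thus $\|\bar\rho\|_{L^\infty}\asymp(1+t)^{-\beta}$, and $R'(t)$ is the largest speed on the support.

\begin{theorem}\label{main}
Let $\gamma>1$, $\alpha>0$ and $0\le\nu<1$. Let $\rho_0,u_0\in L^\infty(\R)$, with $\rho_0$ compactly supported. Then every entropy solution of \eqref{euler}--\eqref{data} satisfies
\begin{equation}\label{unif}
\lim_{t\to\infty}(1+t)^\beta\|(\rho-\bar\rho)(\cdot,t)\|_{L^\infty(\R)}=0 .
\end{equation}
Moreover, put $k_*=\min\{\beta,1-\nu\}$. For every $\vartheta\in(0,1)$ there are $C$ and $t_0$ such that, for $t\ge t_0$ and almost every $|x|\le\vartheta R(t)$,
\begin{equation}\label{rate}
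\Big|\frac{\rho(x,t)}{\bar\rho(x,t)}-1\Big|\le C(1+t)^{-k_*},\qquad
\frac{|u(x,t)-\bar u(x,t)|}{R'(t)}\le C(1+t)^{-\min\{k_*,1/5\}} .
\end{equation}
The exponent $k_*$ in the density estimate cannot be increased.
\end{theorem}

The proof rests on the following local result.

\begin{theorem}\label{local}
There is an absolute constant $N_0$ with the following property. For $\gamma>1$ and $L_0\ge1$ there are $C,\delta_*>0$ such that, if $0<\delta_0\le\delta_*$ and $(\rho,u)$ is an entropy solution with force $f$ on $(-1,1)^2$ satisfying
$$
\sigma+|u|\le L_0,\qquad \iint\big(|\rho-1|^2+|m|^2\big)\,dx\,dt+\|f\|_{L^\infty}\le\delta_0^{N_0},
$$
then $|\rho-1|+|u|\le C\delta_0$ almost everywhere in $(-\frac14,\frac14)^2$.
\end{theorem}

\begin{remark}
For $\nu=0$, \eqref{rate} gives $|\rho-\bar\rho|\le C(1+t)^{-2/(\gamma+1)}$ in the interior. This is the rate of \cite{LZ}, now without smallness or smoothness. The two branches of $k_*$ meet at $\nu=\gamma/(\gamma+2)$, as in \cite{GHW,LX}, and the $L^1$ exponent of \cite{LX} is less than $k_*/2$. We do not claim \eqref{rate} up to the edges of the gas, nor that the exponent $1/5$ is optimal.
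\end{remark}

\begin{remark}\label{sym}
Galilean transformations and the scaling $(x,u,\sigma,f)\mapsto c\,(x,u,\sigma,f)$ preserve entropy solutions. Hence Theorem~\ref{local} applies near any non-vacuum state. In particular, if uniformly bounded entropy solutions with uniformly bounded forces converge in $L^1_{\rm loc}$ to a continuous limit without vacuum, they converge locally uniformly.
\end{remark}

We outline the proof of Theorem~\ref{local}. Consider averages of the momentum flux $\rho u^2+p$ over time intervals of length $h$ at a fixed position, and let $G$ be the amount by which such an average exceeds $p(1)-\delta_0$. We prove $G>0$ by induction from large to small $h$. Passing shocks increase the flux, so the task is to show that rarefactions at scale $h$ are small \emph{compared with $G$}. Positivity at the larger scales controls the solution in a backward cone by a quantity $\delta$ close to $G$, even if much stronger waves lie just outside the cone. In that cone each wave family has a potential that nearly satisfies the Hopf--Lax formula, and the dissipation is smaller than the energy by a power of $\delta$. The potentials are therefore nearly concave, which is the required bound on rarefactions.

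Several tools are adapted from earlier work. Lemma~\ref{back} plays the role of Dafermos's backward characteristics \cite{DAF}. Testing an entropy inequality with a potential to obtain a viscosity inequality is an idea of De Lellis, Otto and Westdickenberg \cite{DOW} for Burgers' equation. Bounds on Riemann invariants that depend on integrals of the solution were used by Tsuge \cite{TSU} to construct solutions. In Section~5 we use Liu's solution as the reference flow, as in \cite{LZ}, a Lyapunov functional of the type in \cite{CCT}, and the gain from centring the mass, known for the porous medium equation \cite{CDT}.

\section{Some lemmas and a priori estimates}
In Sections~3 and~4, $(\rho,u)$ is an entropy solution with force $f$ and $\sigma+|u|\le L_0$. Constants depend only on $\gamma$ and $L_0$. Put
$$
\cL=\partial_t+(\theta\xi+(1-\theta)u)\partial_x+f\partial_\xi,\qquad D_+=\partial_t+(u+\theta\sigma)\partial_x,
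$$
and $\cK=\{(x,t,\xi):\rho>0,\ |\xi-u|\le\sigma\}$.

\begin{lemma}\label{max}
Let $\phi(x,t,\xi)$ be Lipschitz for bounded $\xi$ and convex in $\xi$, with $(x,t)$ in a rectangle. Suppose $\phi\le0$ a.e.\ on $\cK$ near the bottom and the lateral sides. Suppose also that, for some $\epsilon>0$, we have $\cL\phi\le0$ at almost every point of $\cK$ where
\begin{equation}\label{touch}
\phi(x,t,\xi)>0\quad\text{and}\quad\max_{|\xi'-u|\le\sigma}\phi(x,t,\xi')\le\epsilon .
\end{equation}
Then $\phi\le0$ a.e.\ on $\cK$.
\end{lemma}

\begin{proof}
For $|\xi|\le L_0$, a smooth $g(x,t,\xi)$ that is convex in $\xi$ equals an affine function of $\xi$ plus $\int_{-L_0}^{L_0}g_{\xi\xi}(x,t,k)(\xi-k)_+dk$. Now \eqref{ent} is an equality for affine generators and holds for $(\xi-k)_+$ by approximation. Hence
\begin{equation}\label{kin}
\partial_t\big(\rho\langle g\rangle\big)+\partial_x\big(\rho\langle(\theta\xi+(1-\theta)u)g\rangle\big)\le\rho\langle\cL g\rangle .
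\end{equation}
This extends to Lipschitz $g$ by mollification, because $\rho\langle\cdot\rangle\,dx\,dt$ is absolutely continuous in $(x,t,\xi)$.

Let $t_*$ be the supremum of the times up to which $\phi\le0$ a.e.\ on $\cK$, and let $C_*>0$ bound $\cL\phi$. Taking $g=(\phi-C_*(t-t_*)_+)_+$ and integrating in $x$ gives $\phi\le\epsilon$ on $\cK$ until time $t_*+\epsilon/C_*$. Taking $g=\phi_+$ then gives $\phi\le0$ until that time. So $t_*$ is the final time.
\end{proof}

\begin{lemma}\label{back}
Let $\cD\Subset\Omega$ be an open convex polygon of duration at most $T$. Let $\{\Xi_v\}$ be a family of Lipschitz functions with $D_+\Xi_v\ge0$ a.e.\ on $\cD\cap\{\rho>0,\ u+\sigma>k\}$. Suppose every neighbourhood of $X=(x,t)\in\cD$ meets $\{\rho>0,\ u+\sigma>k'\}$ in positive measure, where $k'>k+T\|f\|_\infty$. Then there is $X'=(x',t')\in\partial\cD$ with $t'\le t$ and $\Xi_v(X')\le\Xi_v(X)$ for all $v$.
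\end{lemma}

\begin{proof}
By compactness it suffices to treat finite families. Taking the maximum of the functions $\Xi_v-\Xi_v(X)$ reduces this to a single $\Xi$. If the claim fails, we may add a constant so that $\Xi(X)<0$, while $\Xi\ge c>0$ on $\partial\cD$ up to a time slightly later than $t$. We work up to that time.

Let $t_1$ be the initial time of $\cD$, and choose $f_1>\|f\|_\infty$ with $k+f_1T<k'$. At time $s$ put
$$W=\min\{L_0+1,\ k+f_1(s-t_1)+\Lambda\Xi_+\}$$
in $\cD$, and $W=L_0+1$ outside. For large $\Lambda$ this function is Lipschitz. For $\phi=\xi-W$, condition \eqref{touch} gives $u+\sigma>k$ and $|\xi-u-\sigma|\le\epsilon$. Thus $\cL\phi\le f-f_1+O(\epsilon)<0$ for small $\epsilon$. Lemma~\ref{max} yields $u+\sigma\le W<k'$ in the gas near $X$, a contradiction.
\end{proof}

Dissipated entropies need not have Lipschitz potentials. The next lemma supplies a substitute.

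\begin{lemma}\label{pot}
Let $\eta,q$ be bounded by $C$ on $\R\times(t_1,t_2)$. Suppose both vanish for large negative $x$, $\eta$ vanishes for large positive $x$, and $\eta_t+q_x$ is a measure of total variation $d$. Then there are a function $\Psi$ with $|\nabla\Psi|\le C$ and a function $0\le j(t)\le C$ with $\int j\,dt\le Cd$ such that, almost everywhere,
$$
\Big|\Psi-\int_{-\infty}^x\eta\Big|\le Cd,\qquad|\Psi_x-\eta|+|\Psi_t+q|\le j(t),\qquad D_+\Psi\ge(u+\theta\sigma)\eta-q .
$$
\end{lemma}

\begin{proof}
Let $\pi$ be the time marginal of $|\eta_t+q_x|$, and put $\Psi^0=\int_{-\infty}^x\eta+\pi((t_1,t))$. Then $\Psi^0_x=\eta$ and $0\le\Psi^0_t+q\le2\pi$. Take the version of $\Psi^0$ that is Lipschitz in $x$ and left continuous in $t$. For a large constant $\Lambda$ set
$$\Psi(x,t)=\inf_{t_1<s\le t}\{\Psi^0(x,s)+\Lambda(t-s)\}.$$
This function is Lipschitz and $\Psi^0-2d\le\Psi\le\Psi^0$. Where $\Psi=\Psi^0$, the partial derivatives agree a.e. Where $\Psi<\Psi^0$, we have $\Psi_t=\Lambda$ a.e., so the last inequality holds there too. The second case occurs only at times when the maximal function of $\pi$ exceeds $1$. These form a set $B$ with $|B|\le Cd$. Take $j=C\min\{1,\,d\pi/dt+1_B\}$.
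\end{proof}

Fix a reference state $(1,u^\circ)$ with $|u^\circ|$ small. Put $\tilde u=u-u^\circ$, $\omega=\frac{1+\theta}2$, and
$$
w_\pm=\sigma-1\pm\tilde u,\qquad |w|=|w_+|+|w_-|,\qquad c_\pm=u^\circ\pm\theta,\qquad \chi_\pm=x-c_\pm t .
$$
With $I=[p(\rho)-p(1)-p'(1)(\rho-1)]/(\gamma-1)$, define
$$
\ell_\pm=\rho\tilde u\pm\theta(\rho-1),\quad S=\rho\tilde u^2+(\gamma-1)I,\quad e=\tfrac12\rho\tilde u^2+I,\quad q=ue+\tilde u(p-p(1)).
$$
These are continuous on the compact set of states $(\sigma,u)$, vacuum included, and $e\asymp S\asymp\ell_+^2+\ell_-^2\asymp|w|^2$. Moreover
\begin{equation}\label{taylor}
\ell_\pm=\pm w_\pm+O(|w|^2),\qquad 4e=\sum_\pm\ell_\pm^2+O(|w|^3),\qquad 4q=\sum_\pm c_\pm\ell_\pm^2+O(|w|^3).
\end{equation}
The dissipation $\mu=\rho\tilde uf-e_t-q_x$ is a nonnegative measure. Applying \eqref{ent} to $C\xi^2\pm g$ shows that the dissipation of any entropy with a fixed $C^2$ generator lies between $-C\mu$ and $C\mu$.

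For an entropy $\eta$ with flux $q_\eta$, both normalized by constants to vanish at the reference state, put $\cN[\eta]=(u+\theta\sigma)\eta-q_\eta$. Since $\partial_{w_\pm}q_\eta=(u\pm\theta\sigma)\partial_{w_\pm}\eta$,
\begin{equation}\label{dN}
\partial_{w_+}\cN[\eta]=\omega\eta,\qquad\text{and}\qquad \frac{d}{d\sigma}\cN[\eta]=2\theta\sigma\frac{d\eta}{d\sigma}-(1-\theta)\eta\quad\text{along }\{w_+=0\}.
\end{equation}

\begin{lemma}\label{alg}
{\rm(i)} On the triangle $\{w_+\le0,\ w_-\le0\}$,
$$
c_-e\le q\le c_+e,\qquad (p(1)-p)\big(I-\tfrac12\rho\tilde u^2\big)\ge c|w|^4,\qquad p(1)-p-\rho\tilde u^2\ge c|w| .
$$
{\rm(ii)} There are $C_1,k_0>0$ such that $\cN[\ell_++C_1e]\ge c|w|^2$ whenever $w_+\ge-2k_0$.

\noindent{\rm(iii)} There is an entropy $\eta_2$ with a polynomial generator such that $|\eta_2|+|q_{\eta_2}|\le Ce$ and $\cN[\ell_++\eta_2]=\frac\omega2w_+^2+O(|w|^3)$. For small $k_0$, $|w_+|\le2k_0$ and $w_-\le k_0$, it satisfies
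$$
\cN[\ell_++\eta_2]\ge\tfrac\omega2w_+^2+c|w_-|^3-C|w_+|^3-C\max\{w_-,0\}^3 .
$$
\end{lemma}

\begin{proof}
We may assume $u^\circ=0$.

(i) Here $|u|\le1-\sigma$. We have $I=\theta\rho\int_\sigma^1s((s/\sigma)^{1/\theta}-1)\,ds$. The integrand is at least $\exp(\frac{s-\sigma}\theta)-1$, since $\log(s/\sigma)\ge(s-\sigma)/s$ and $s\le1$. Thus
$$
I\ge\rho\theta^2\big(\tfrac12\Lambda^2+\tfrac16\Lambda^3+\tfrac1{24}\Lambda^4\big),\qquad\Lambda=(1-\sigma)/\theta\ge|u|/\theta .
$$
Together with $I=p(1)$ at vacuum, this gives the second inequality. It also gives $\rho|u|(1-\sigma)\le e$, and $\frac12\rho|u|^3\le\theta e$ because $1+\frac s6+\frac{s^2}{24}\ge\frac s2$. As $q=\frac12\rho u(u^2-\theta(1-\sigma^2))$, the first inequality follows. The third follows from
$$\frac d{d\sigma}\big[\rho(1-\sigma)^2+p\big]=\frac{\rho}{\theta\sigma}(1-\sigma-\theta\sigma)^2 .$$

(ii) We have $\cN[e]=\theta\sigma e+u(p(1)-p)$. On $\{w_+=0\}$ this is positive for $w_-\ne0$ and equals $\frac\theta2w_-^2+O(|w_-|^3)$. It is also positive at vacuum states with $w_+\ge0$. By \eqref{dN}, $\cN[e]>0$ on $\{w_+\ge0,\ w\neq0\}$. Also by \eqref{dN}, the quadratic part of $\cN[\ell_+]$ is $\frac\omega2w_+^2$ plus a multiple of $w_-^2$. So the claim holds near $w=0$ for large $C_1$. By compactness it holds on $\{w_+\ge0\}$ after increasing $C_1$, and then on $\{w_+\ge-2k_0\}$ for small $k_0$.

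(iii) Let $m_i$ be the value of $\langle(1-\xi)^i\rangle$ at the reference state. The beta integral gives $m_i/m_{i-1}=2\theta(\lambda+i)/(1+\theta i)$. Let $\eta_*$ be the normalized entropy generated by
$$
g_*(\xi)=\sum_{i=0}^3(-1)^i\binom3i\frac{\lambda+i}{(1+\theta i)m_i}(1-\xi)^i .
$$
On $\{w_+=0\}$ it equals $\sum_i(-1)^i\binom3i\frac{\lambda+i}{1+\theta i}\sigma^{i+1/\theta}$ up to a constant. At the reference state, its derivative along this line and its $u$-derivative $\langle g_*'\rangle$ are multiples of $\sum(-1)^i\binom3i(\lambda+i)$ and $\sum(-1)^i\binom3ii$. Both sums vanish, so $\eta_*$ and its flux are $O(|w|^2)$.

Put $H(\sigma)=\sigma^{\lambda+1}(1-\sigma)^3$. On $\{w_+=0\}$, \eqref{dN} gives $\cN[\eta_*]''=2\sigma^{\lambda+1}H''$. Integrating by parts twice, we find for $\sigma\le1$
$$
\tfrac12\cN[\eta_*]=\sigma^{\lambda+1}H(\sigma)+(\lambda+1)\int_\sigma^1s^{\lambda-1}\big((\lambda+2)s-\lambda\sigma\big)H(s)\,ds\ge c(1-\sigma)^3 .
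$$
Choose $c_*$ so that $\cN[\ell_++c_*e]=O(|w_-|^3)$ on this line, and put $\eta_2=c_*e+K\eta_*$ with $K$ large. The inequality then holds for $w_+=0$. Near $w=0$, \eqref{dN} shows that moving off the line adds $\frac\omega2w_+^2+O(|w_+||w|^2)$, and Young's inequality applies. Away from $w=0$ we use continuity.
\end{proof}

Let $F=(F_1,F_2)=(m,\rho u^2+p)$, with value $F^\circ$ at the reference state. The flux of $\ell_\pm$ is
\begin{equation}\label{flux}
c_\pm\ell_\pm+S=(F_2-F_2^\circ)-c_\mp(F_1-F_1^\circ).
\end{equation}
So there are Lipschitz functions $\Phi_\pm$, vanishing at the origin, with
$$
\partial_x\Phi_\pm=\ell_\pm,\qquad\partial_t\Phi_\pm=-c_\pm\ell_\pm-S+\int_0^x\rho f\,dx' .
$$
In $\{|x|\le CT\}$, along almost every segment of speed $c_\pm+v$,
\begin{equation}\label{sub}
\frac{d\Phi_\pm}{dt}\le Cv^2-ce+C\|f\|_\infty T .
\end{equation}
Without the term $ce$, the integrated inequality holds on every segment by continuity. We also use the corrected phase
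\begin{equation}\label{phase}
z=\chi_++\frac{1-\theta}{4\theta}(\Phi_+-\Phi_-),\qquad z_x=\omega+\frac{1-\theta}2\rho,\qquad D_+z=\omega w_++O(|w|^2).
\end{equation}
Where $w_\pm$ are bounded above by a small constant, $(z,t)$ are bi-Lipschitz coordinates.

Let $0\le\psi\le1$ be a locally Lipschitz cutoff on a time strip of duration at most $T$, supported in $|x|\le CT$. Assume $4\|f\|_\infty T\le k_0$, and put
$$
\cE[\psi]=\esssup_t\int\psi e\,dx+\iint(e\psi_t+q\psi_x)_+\,dx\,dt+\|f\|_\infty T^2 .
$$
By the energy balance, $C\cE[\psi]$ bounds both $\iint\psi\,d\mu$ and the total variation of $(\psi e)_t+(\psi q)_x$. Call a point \emph{$k$-regular} if each of its neighbourhoods meets $\{\rho>0,\ w_+>k\}$ in positive measure, and \emph{regular} if it is $(-k_0)$-regular. Almost every point where $e$ is sufficiently small is regular.

\begin{lemma}\label{HL}
Let $\cD\subset\{\psi=1\}$ be an open convex polygon.

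{\rm(i)} If $X\in\cD$ is $k$-regular, $k\ge-k_0$, there is $X'\in\partial\cD$, earlier than $X$ by a time $\tau>0$, with
\begin{equation}\label{crude}
\Phi_+(X)-\Phi_+(X')\ge c\,\frac{(\chi_+(X)-\chi_+(X'))^2}\tau+c\max\{k,0\}^2\tau-C\cE[\psi].
\end{equation}

{\rm(ii)} Suppose that the time slices of $\{\psi=1\}$ are intervals, that $\int|\nabla\psi|\,dx\le C$, and that $w_\pm\le\hat\delta$ on $\{\psi=1\}$, with $\hat\delta>0$ small. Put $d=\iint\psi\,d\mu+\|f\|_\infty T^2$. Then there are a Lipschitz function $\Theta=\Phi_++\Psi$ and a bounded $j(t)\ge0$ with $\int j\le Cd$ such that, a.e.\ on $\{\psi=1\}$,
\begin{equation}\label{Psi}
\begin{gathered}
|\nabla\Psi|\le C(e+j),\qquad|\Psi(x',t)-\Psi(x,t)|\le C\Big|\int_x^{x'}e\Big|+Cd,\\
\osc\Psi\le C\Big(\esssup_t\int\psi e+\iint|\nabla\psi|e+d\Big),
\end{gathered}
\end{equation}
and, in the coordinates $(z,t)$,
\begin{equation}\label{HJ}
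\big|\Theta_t+\tfrac\omega2\Theta_z^2\big|+|\Theta_z-\ell_+|^2\le C(|w|^3+j).
\end{equation}
For every regular $X\in\cD$ there is $X'\in\partial\cD$, earlier by a time $\tau\ge0$, with
\begin{equation}\label{fine}
\Theta(X)-\Theta(X')\ge v\,(z(X)-z(X'))-\tfrac\omega2v^2\tau-C\hat\delta^3T-Cd\qquad\text{for all }|v|\le\hat\delta .
\end{equation}
\end{lemma}

\begin{proof}
(i) Apply Lemma~\ref{pot} to $(\psi e,\psi q)$, obtaining $\Psi$ with $|\Psi|\le C\cE[\psi]$. By Lemma~\ref{alg}(ii), on $\{w_+\ge-2k_0\}$ and for every $v\in\R$,
$$D_+(\Phi_++C_1\Psi)\ge c|w|^2-C\|f\|_\infty T\ge vD_+\chi_+-Cv^2+\tfrac c2w_+^2-C\|f\|_\infty T .$$
Use Lemma~\ref{back} for the resulting family, with a level of $w_+$ just below $k-\|f\|_\infty T$, and optimize in $v$.

(ii) Let $g=\eta_2\psi_t+q_{\eta_2}\psi_x$. Apply Lemma~\ref{pot} to $(\psi\eta_2,\ \psi q_{\eta_2}-\int_{-\infty}^xg)$, whose divergence has mass at most $Cd$. On $\{\psi=1\}$ the function $\int_{-\infty}^xg$ depends only on $t$. Subtracting its time integral gives $\Psi$ and \eqref{Psi}. We include $C\|f\|_\infty T$ in $j$.

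Now $\Theta_z=w_++O(|w|^2+j)$ and $D_+\Theta=\frac\omega2w_+^2+O(|w|^3+j)$. In the coordinates $(z,t)$ we have $\Theta_t=D_+\Theta-\Theta_zD_+z$, which gives \eqref{HJ}. Finally, let $w_+\ge-2k_0$ and $|v|\le\hat\delta$. By Lemma~\ref{alg}(iii) and \eqref{phase},
$$
\cN[\ell_++\eta_2]-vD_+z+\tfrac\omega2v^2\ge\tfrac\omega2(w_+-v)^2+c|w_-|^3-C\big(|w_+|^3+\hat\delta|w|^2+\hat\delta^3\big)\ge-C\hat\delta^3,
$$
provided $k_0$ was fixed small enough. Lemma~\ref{back} gives \eqref{fine}.
\end{proof}

The reflection $(x,u)\mapsto(-x,-u)$ exchanges $\Phi_+$ and $\Phi_-$. Every statement about one family therefore has a counterpart for the other.

\section{Key intermediate estimates}
In this section we prove Theorem~\ref{local}. The averages
$$\bar F(x,t,h)=\frac1h\int_{t-h}^tF(x,s)\,ds$$
have a continuous version, since \eqref{flux} expresses them through increments of $\Phi_\pm$. Define the backward cones
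$$\cC(T,\delta)=\{-T<t<0,\ (c_++\delta)t<x<(c_--\delta)t\}.$$
Let $\psi_\delta$ be the piecewise linear function of $x/t$ that equals $1$ on $\cC(\infty,\delta)$ and $0$ outside $\cC(\infty,2\delta)$. Let $\cE(T,\delta)$ be $\cE[\psi_\delta]$ on the strip $-T<t<0$.

We fix $\iota=10^{-4}$. A small constant $c_1$ is chosen below, and $\delta_0$ is small depending on $c_1$. Until the proof of Theorem~\ref{local} we assume, in the region considered, that $|f|\le1$, $|u^\circ|\le C\delta_0$, $w_\pm\le C\delta_0$, and that for a given $h>0$
\begin{equation}\label{low}
\bar F_2(x,t,s)\ge F_2^\circ\qquad\text{for all }s\ge2h .
\end{equation}
We say that $\mathbf H(T,\delta)$ holds if $\delta\le\delta_0^{1/5}$, $T\le\delta^4$, $2h\le\delta T$, and
\begin{gather}
|\bar F(0,t,2h)-F^\circ|\le c_1\delta\quad\text{for }t=0,-2h,-4h,\dots,\ t\ge-T,\label{vert}\\
\cE(T,\delta)\le\delta^2T.\label{energy}
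\end{gather}
The points $(0,t)$ in \eqref{vert} are called grid points. By \eqref{flux}, there are functions $\varphi_\pm$ on $\R$ with $|\varphi_\pm'|\le Cc_1\delta\le\delta$ such that $\Phi_\pm=\varphi_\pm(\chi_\pm)$ at the grid points. A segment or strip is \emph{almost characteristic} if its speed is within $\delta$ of $c_+$ or $c_-$.

\begin{lemma}\label{cone}
Assume $\mathbf H(T,\delta)$. Then in $\cC(T/100,\delta)$
\begin{equation}\label{Phi}
|\Phi_\pm-\varphi_\pm(\chi_\pm)|\le C\delta^2T,\qquad|z-\chi_+|\le C(c_1\delta|t|+\delta^2T),
\end{equation}
and, along almost every almost characteristic segment in this cone,
\begin{equation}\label{line}
\int e\,dt\le C\delta^2T .
\end{equation}
Let $r=\delta^{1+40\iota}T$, and let $\cC^\circ$ be the set of points of $\cC(T/200,\delta)$ at distance at least $r$ from its lateral sides. Then $w_\pm\le\hat\delta:=C\delta^{1-40\iota}$ on $\cC^\circ$. For every almost characteristic strip $\Sigma$ of width $l\ge r$,
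\begin{equation}\label{cubic}
\iint_{\Sigma\cap\cC^\circ}|w|^3\le C\delta^{12/5}\,Tl .
\end{equation}
\end{lemma}

\begin{proof}
Write $E=\delta^2T$ and $\chi=\chi_+$. By \eqref{energy}, the integral of $|\nabla\Phi_\pm|$ over the part of $\cC(T,\delta)$ in a disc of radius $s$ is at most $Cs\sqrt{sE}$. Morrey's lemma gives
\begin{equation}\label{holder}
|\Phi_\pm(X)-\Phi_\pm(X')|\le C\sqrt{E|X-X'|}\quad\text{in }\cC(T,\delta).
\end{equation}
Also by \eqref{energy}, every point of the cone is within $CE$ of a regular point. Displacements of this size are harmless, because $\Phi_\pm$ are Lipschitz.

\emph{Step 1: the lower bound in $\cC(T/10,\delta)$.} Let $X'$ lie on the left side of $\cC(T,\delta)$, or on its base with $\chi(X')\le c_+T/2$. A segment of speed $c_++O(\delta)$ joins $X'$ to a later grid point. So \eqref{sub} gives $\Phi_+(X')\ge\varphi_+(\chi(X'))-CE$.

It suffices to consider regular $X$ at distance at least $C'E$ from the right side, with $C'$ large. Take $X'$ from \eqref{crude} with $\cD=\cC(T,\delta)$, and put $D=\chi(X)-\chi(X')$. If $X'$ is not of the above kind, then $|D|\ge c(\tau+C'E)$. But then \eqref{crude} and \eqref{holder} give $|D|\le CE$, which is impossible for large $C'$. Hence
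$$\Phi_+(X)\ge\varphi_+(\chi(X))-\delta|D|+cD^2/T-CE\ge\varphi_+(\chi(X))-CE .$$
The same bound holds for $\Phi_-$.

\emph{Step 2: the upper bound.} Move a point of $\cC(T/100,\delta)$ backward with speed $c_+$ to $X=(x,-T/20)$, so that $x\le-cT$. By \eqref{sub} it suffices to bound $\Phi_+(X)$. Choose a grid point $P$ with
$$K\delta T\le\chi(P)-\chi(X)\le(K+C)\delta T .$$
Apply \eqref{crude} at a regular point within $CE$ of $P$, in the part of $\cC(T/10,\delta)$ to the right of $X$. With Step~1 this gives
$$|\chi(X')-\chi(P)|\le C\delta T,\qquad\Phi_+(X')\le\varphi_+(\chi(P))+CE,$$
where $C$ does not depend on $K$. For $K$ large and fixed, the first inequality excludes the base and both lateral sides. So $X'$ lies vertically below $X$, at a distance between $\delta T\ge2h$ and $C\delta T$.

By \eqref{flux} and \eqref{low}, $c_+\Phi_++|c_-|\Phi_-$ increases by at most $CT^2$ from $X'$ to $X$. Step~1 bounds $\Phi_-(X)$ from below. A segment of speed $c_-+O(\delta)$ joins an earlier grid point to $X'$, so \eqref{sub} bounds $\Phi_-(X')$ from above. Together these give $\Phi_-(X')-\Phi_-(X)\le CE$. Hence $\Phi_+(X)\le\Phi_+(X')+CE$, which proves \eqref{Phi}. Estimate \eqref{line} now follows from \eqref{sub}.

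\emph{Step 3: the pointwise bound.} Let $X$ be $k$-regular, $k>0$, and within $r/2$ of $\cC^\circ$. Apply \eqref{crude} in a parallelogram $|\chi-\chi(X)|<cr$ extending a time $cT$ into the past. By \eqref{Phi}, $D^2/\tau+k^2\tau\le CE$, where either $|D|=cr$ or $\tau=cT$. Thus $k\le CE/r=C\delta^{1-40\iota}$.

\emph{Step 4: the cubic bound.} Let $B$ be a disc of radius $r/2$ centred in $\cC^\circ$. Let the subscript $c$ refer to the state with $w_+=w_-=\hat\delta$, taken as a new reference state. On $B$ the solution lies in the triangle of this state, and Lemma~\ref{alg}(i) applies after scaling.

Let $\Pi$ be the potential of $\rho(u-u_c)$, with flux $\rho u(u-u_c)+p-p_c$ and the same force term as $\Phi_\pm$. It is a combination of $\Phi_\pm$ and a linear function with gradient $O(\hat\delta)$. So $\osc_B\Pi\le C\hat\delta r$ by \eqref{Phi}. A direct computation gives
$$e_c\Pi_t+q_c\Pi_x=(p_c-p)\big(I_c-\tfrac12\rho(u-u_c)^2\big)+O(Te_c).$$
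Test the inequality for $e_c$ with $\max_B\Pi-\Pi$ times a cutoff. This yields
$$\iint_{B/2}|w|^4\le C\hat\delta\iint_B(e+\hat\delta^2),\qquad\text{hence}\qquad\iint_{B/2}|w|^3\le C\hat\delta^{1/2}\iint_B(e+\hat\delta^2).$$
Sum over a covering of $\Sigma\cap\cC^\circ$ with bounded overlap, and use \eqref{line} and $\hat\delta^{5/2}\le C\delta^{12/5}$.
\end{proof}

In a tube with little dissipation, $\ell_+$ is close to a function of bounded variation.

\begin{lemma}\label{tube}
There is a constant $\Lambda$ with the following property. Assume $\mathbf H(T,\delta)$, let $t_2>-T/1000$, and let
$$\cT=\{|\chi_+-\chi_0|<2\Lambda\delta T,\ -T/200<t<t_2\}\subset\cC^\circ,\qquad\varpi=\delta^{2/5}+\frac{\mu(\cT)}{\delta^2T}.$$
On $\cT'=\{|\chi_+-\chi_0|<\delta T,\ -T/1000<t<t_2\}$ there is a function $\ell^*$ whose supremum and variation on each time slice are at most $C\delta$, such that
$$\iint_{\cT'}\frac{t_2-t}T\,|\ell_+-\ell^*|^2\le C\delta^3T^2\varpi^{1/9}.$$
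\end{lemma}

\begin{proof}
Use Lemma~\ref{HL}(ii) with a cutoff $\psi(\chi_+)$ supported in $\cT$ and equal to $1$ for $|\chi_+-\chi_0|\le\Lambda\delta T$. By \eqref{energy} and \eqref{line}, $\osc\Psi\le C\delta^2T$ independently of $\Lambda$, and $\varpi\le C$. Put
$$Z=\frac{z-\chi_0}{\delta T},\qquad s=\frac tT,\qquad V=\frac{\omega\Theta}{\delta^2T}.$$
By \eqref{HJ} and Lemma~\ref{cone}, on $|Z|\le\Lambda-1$ we have
$$\osc V+\|V_Z\|_{L^2}\le C,\qquad\|V_s+\tfrac12V_Z^2\|_{L^1}+\|V_Z-\omega\ell_+/\delta\|_{L^2}^2\le C\varpi .$$
Choose $s_1\in(-\frac1{200},-\frac1{400})$ with $\|V_Z(\cdot,s_1)\|_{L^2}\le C$. On $\{|Z|\le3,\ -\frac1{500}<s<t_2/T\}$ define
$$V^*(Z,s)=\min_{|Z'|\le\Lambda-2}\Big\{V(Z',s_1)+\frac{(Z-Z')^2}{2(s-s_1)}\Big\}.$$
This function is Lipschitz, is semiconcave in $Z$, and satisfies $V_s^*+\frac12(V_Z^*)^2=0$ a.e. In particular $V_Z^*$ has bounded supremum and variation on each slice.

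Apply \eqref{fine} at a regular point of this set, with $\cD=\{|\chi_+-\chi_0|<\Lambda\delta T,\ s_1T<t<t_2\}$. The choices $v=\pm2\delta$ and \eqref{Phi} give $|z(X)-z(X')|\le C\delta T$, independently of $\Lambda$. For large $\Lambda$, the point $X'$ thus lies on the base and has $|Z'|\le\Lambda-2$. Optimizing in $v$ gives $V\ge V^*-C\varpi$. The points that are not regular have measure at most $C\delta^2$, by \eqref{line}.

Conversely, integrate $V_s+vV_Z\le\frac12v^2+|V_s+\frac12V_Z^2|$ along the translates, by $0<\epsilon'<\epsilon$, of a minimizing segment, and average in $\epsilon'$. The mean of $V(\cdot,s)$ over $[Z,Z+\epsilon]$ is then at most $V^*(Z,s)+C(\sqrt\epsilon+\varpi/\epsilon)$. This mean differs from $V$ by $O(\epsilon)$ in $L^1$. With $\epsilon=c\varpi^{2/3}$ we obtain $\|V-V^*\|_{L^1}\le C\varpi^{1/3}$.

Let $\zeta$ be $t_2/T-s$ times a cutoff equal to $1$ for $|Z|\le2$, $s\ge-\frac1{1000}$. Let $W$ be the mollification of $V_Z^*$ in $Z$ at a new scale $\epsilon$. Then
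$$\tfrac12(V_Z-V^*_Z)^2=\tfrac12\big(V_Z^2-(V^*_Z)^2\big)-(V-V^*)_ZW-(V_Z-V_Z^*)(V_Z^*-W).$$
Multiply by $\zeta$ and integrate. In the first term use the two equations and integrate by parts in $s$. In the second integrate by parts in $Z$. The total is at most $C(\varpi^{1/3}+\varpi^{1/3}/\epsilon+\sqrt\epsilon)$. Take $\epsilon=c\varpi^{2/9}$ and $\ell^*=\delta V_Z^*/\omega$.
\end{proof}

For the next two lemmas put $L=4^{4/\iota}$, $T_1=\delta^{-40\iota}T$, $\delta_1=\delta^{1-10\iota^2}$, and assume
\begin{equation}\label{two}
\mathbf H(LT,4\delta)\quad\text{and}\quad\mathbf H(T_1,\delta_1).
\end{equation}
Unless stated otherwise, $\varphi_\pm$, $r$, $\hat\delta$ and Lemma~\ref{cone} refer to the pair $(LT,4\delta)$. Write the cone $\cC(\infty,\delta)$ as $\{t<t_b(x)\}$. Let $\psi'$ be the piecewise linear function of $t_b(x)-t$ that rises from $0$ to $1$ on $[Cr,2Cr]$. Here $C$ is chosen so that its support for $t>-3T$ lies in $\cC^\circ$. Put $\cC'=\{\psi'=1,\ t>-T\}$ and $E'=\delta^{2+10\iota}T$.

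\begin{lemma}\label{step}
Under \eqref{two} we have $\cE(T,\delta)\le\delta^2T$. Moreover, for a.e.\ $t$ and every interval $J$ in the slice of $\cC'$ at time $t$,
\begin{equation}\label{diss}
\iint_{t>-T}\psi'\,d\mu\le CE',\qquad\int_Je\,dx\le C(E'+\delta^2|J|).
\end{equation}
\end{lemma}

\begin{proof}
Let a superscript $l$ denote mollification in space at the scale $l=\delta^{1-20\iota}T$. The linear waves $\alpha_\pm=(\varphi_\pm')^l(\chi_\pm)$ satisfy $|\alpha_\pm|\le Cc_1\delta$ and $|\partial_x\alpha_\pm|\le C\delta^{20\iota}/T$. We claim that
\begin{equation}\label{base}
\iint_{\cC(3T,2\delta)\cap\{t<-2T\}}|\ell_\pm-\alpha_\pm|^2\le CE'T .
\end{equation}
The layers of width $\delta^{40\iota}T$ along the lateral sides contribute at most $C\delta^{2+40\iota}T^2$, by \eqref{line}. On the remaining set, \eqref{Phi} gives $|\ell_+^l-\alpha_+|\le C\delta^2T/l=C\delta^{1+20\iota}$. It remains to estimate $\ell_+-\ell_+^l$ there.

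Cover this set by the middle halves of $n\asymp T/(\delta_1T_1)$ tubes $\cT'$ from Lemma~\ref{tube} for the pair $(T_1,\delta_1)$, such that the tubes $\cT$ have bounded overlap. End each tube at time $-T$, or earlier if its axis comes within $\frac12\delta^{40\iota}T$ of the right side. Then $t_2-t\ge c\delta^{40\iota}T$ at the points to be covered. The sum of the masses $\mu(\cT)$ is at most $C\delta_1^2T_1$. So the mean of $\varpi$ over the tubes is at most $\delta_1^{2/5}+C/n\le\delta^{1/3}$.

On each slice of the middle half of a tube, $\int|\ell^*-(\ell^*)^l|^2dx\le C\delta_1^2l$. By Lemma~\ref{tube} and Jensen's inequality, the integral of $|\ell_+-\ell_+^l|^2$ is therefore at most
$$Cn\,\delta_1^2\,lT+C\delta^{-80\iota}\,n\,\delta_1^3T_1^2\,\delta^{1/27}\le CE'T .$$
This proves \eqref{base}.

By \eqref{base}, $\int\psi_\delta e\,dx\le C(c_1^2\delta^2T+E')$ on a set of times of positive measure in $(-3T,-2T)$. The quotients $(q-c_+e)_+/e$ and $(c_-e-q)_+/e$ are continuous functions of the state, by \eqref{taylor}. They vanish on the triangle, by Lemma~\ref{alg}(i). So they are $o(1)$ as $\delta_0\to0$ on $\{w_\pm\le C\delta_0\}$. Applying \eqref{line} to the rays through the origin gives
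$$\iint_{t>-3T}(e\,\partial_t\psi_\delta+q\,\partial_x\psi_\delta)_+\le o(1)\,\delta^2T .$$
The energy inequality now yields $\cE(T,\delta)\le C(c_1^2+o(1))\delta^2T\le\delta^2T$ for small $c_1$.

Finally, put
$$\mathfrak e=4e+\sum_\pm(\alpha_\pm^2-2\alpha_\pm\ell_\pm),\qquad\mathfrak q=4q+\sum_\pm\big(c_\pm\alpha_\pm^2-2\alpha_\pm(c_\pm\ell_\pm+S)\big).$$
Then $\mathfrak e_t+\mathfrak q_x=-4\mu-2S\sum_\pm\partial_x\alpha_\pm+O(1)$. By \eqref{taylor} and $\psi'_t+c_\pm\psi'_x\le0$,
$$\mathfrak e\psi'_t+\mathfrak q\psi'_x\le C(|w|^3+\delta|w|^2)|\nabla\psi'| .$$
Integrate against $\psi'$ from an initial time averaged over $(-3T,-2T)$. The initial term is at most $CE'$, by \eqref{base} and \eqref{cubic}. The lateral term is at most $C\delta^{12/5}T$, by \eqref{line} and \eqref{cubic}. The interior terms are at most $C\delta^{2+20\iota}T$. Hence, for a.e.\ $t\in(-2T,0)$,
$$\int\psi'\mathfrak e(x,t)\,dx+4\iint_{\R\times(-2T,t)}\psi'\,d\mu\le CE' .$$
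Distinguishing $|w|\le C\delta$ from $|w|>C\delta$ shows that $\mathfrak e\ge-C\delta^3$ and $e\le\mathfrak e+C\delta^2$ for all states. This gives \eqref{diss}.
\end{proof}

We can now bound the rarefactions that reach the vertex.

\begin{lemma}\label{conc}
Assume \eqref{two} and $h=\delta^{1+\iota}T$. Then $\Delta=\bar F(0,0,h)-\bar F(0,-h,h)$ satisfies
$$\Delta_2-c_\pm\Delta_1\ge-C\delta^{1+\iota}.$$
\end{lemma}

\begin{proof}
Let $P_i=(0,-ih)$ and $\Phi_i=\Phi_+(P_i)$. By \eqref{flux} and reflection, it suffices to prove
\begin{equation}\label{second}
\Phi_0-2\Phi_1+\Phi_2\le C\delta^{1+\iota}h .
\end{equation}
We may assume the left side is positive. Then $\Phi_1-\Phi_0\le Cc_1\delta h$ by \eqref{vert}. Put
$$\tau_0=\delta^{10\iota}T,\qquad v_0=\delta^{1-2\iota},\qquad E''=\delta^{2+6\iota}T .$$

Take $\Theta=\Phi_++\Psi$ from Lemma~\ref{HL}(ii) with the cutoff $\psi'$ on $-T<t<0$, normalized by $\Psi(P_1)=0$. Here $d\le CE'$ by \eqref{diss}, and $\osc\Psi\le C\delta^2T$ on $\cC'$. Integrate $|\nabla\Psi|\le C(e+j)$ along the rays $x=vt$, average over $|v|\le\theta/2$, and then move horizontally. By \eqref{Psi} and \eqref{diss},
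\begin{equation}\label{near}
|\Psi|\le CE'|\log\delta|\le CE''\qquad\text{on }\cC'\cap\{h/2\le|t|\le\tau_0\}.
\end{equation}
Since $\ell_+\le\hat\delta+Ce$, the same two estimates give, within $\cC'$,
\begin{equation}\label{oneside}
\Theta(x+s,t)-\Theta(x,t)\le C(\hat\delta s+E')\qquad(s\ge0).
\end{equation}

\emph{The backward point.} Let $\cD$ be $\cC(T/2,\delta/2)$ translated by $-h/4$ in time. By \eqref{diss} there is a regular point $X$ within $CE'$ of $P_1$. Take $X'$ and $\tau$ from \eqref{fine}, and put $D=z(X)-z(X')$. By \eqref{Phi}, the left side of \eqref{fine} is at most $C\delta^2T+C\delta|D|$. The choices $v=\pm v_0$ therefore give
$$|D|\le C(\delta^\iota h+v_0\tau).$$
This excludes the right side of $\cD$, where $|D|\ge c(h+\tau)$. If $X'$ is on the left side, then by \eqref{Phi}
\begin{equation}\label{left}
D\ge\tfrac23c_+h+\tfrac14\delta\tau,
\end{equation}
and so $\tau\ge ch/v_0=c\delta^{3\iota}T$. If $X'$ is on the base, then $\tau\ge T/3$. In both cases $\tau\gg\tau_0$ and $|D|+h\le Cv_0\tau$. Taking $v=D/(\omega\tau)$ in \eqref{fine}, we obtain
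\begin{equation}\label{lower}
\Phi_1\ge\Theta(X')+\frac{D^2}{2\omega\tau}-CE'' .
\end{equation}

\emph{The competitors.} For $i=0,2$, let $X_i$ be the point with $z=ic_+h$ and $t=-\tau_0$. The segment from $X_i$ to $P_i$ has speed $c_++O(\delta)$. So \eqref{sub} and \eqref{near} give $\Phi_i\le\Theta(X_i)+CE''$.

Join $X'$ to $X_i$ by a segment in the coordinates $(z,t)$. Along it $z\ge-\frac34\delta|t|$ and $|z|\le Cv_0T$. By \eqref{Phi} it lies in $\cC'$, at distance at least $c\delta\tau_0\gg r$ from the lateral sides. Put $r'=\delta^{1+80\iota}T$. For $0<s<r'$, shift the $z$-coordinate of its initial point by $s$ and that of its end point by $s-r'$. By \eqref{oneside}, these shifts cost at most $CE'$ in an upper bound for $\Theta(X_i)-\Theta(X')$.

Along a segment with $dz/dt=v$, \eqref{HJ} gives $d\Theta/dt\le v^2/(2\omega)+C(|w|^3+j)$. Average over $s$. By \eqref{cubic}, the cubic term contributes at most $C\delta^{12/5}T\cdot v_0T/r'\le CE'$. Replacing the duration by $\tau$, and the displacement by $D+(i-1)c_+h$, costs at most $Cv_0^2\tau_0=CE''$. With \eqref{lower} we conclude that
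\begin{equation}\label{comp}
\Phi_i-\Phi_1\le\frac{(D+(i-1)c_+h)^2-D^2}{2\omega\tau}+CE'',\qquad i=0,2 .
\end{equation}
If \eqref{left} held, the case $i=0$ would give $c\delta h\le Cc_1\delta h+CE''$. This is false for small $c_1$, because $E''=\delta^{1+5\iota}h$. So $\tau\ge T/3$. Adding the two inequalities \eqref{comp} now bounds the left side of \eqref{second} by $C(h^2/T+E'')\le C\delta^{1+\iota}h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
\emph{Step 1: the upper bound.} Use the reference state $(1,0)$ and a cutoff $\psi(x)$ equal to $1$ on $|x|\le\frac78$. The energy inequality gives $\cE[\psi]\le C\delta_0^{N_0}$ on $|t|<\frac78$. As in \eqref{holder}, $\osc\Phi_\pm\le C\delta_0^{N_0/2}$ on $(-\frac78,\frac78)^2$. At a $\delta_0$-regular point of $(-\frac34,\frac34)^2$, \eqref{crude} would give $\delta_0^2\le C\delta_0^{N_0/2}$. So for $N_0>4$ we have $\sigma+|u|\le1+\delta_0$ on this square. Lemma~\ref{alg}(i), scaled to the corner $\sigma=1+\delta_0$, $u=0$, then gives
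\begin{equation}\label{gap}
|\sigma-1|+|u|\le C\big(p(1)+C\delta_0-F_2\big)\qquad\text{on }(-\tfrac34,\tfrac34)^2.
\end{equation}
It remains to show that $F_2\ge p(1)-\delta_0$ a.e.\ in $(-\frac14,\frac14)^2$.

\emph{Step 2: the induction hypothesis.} Put
$$G(x,t,h)=\bar F_2(x,t,h)-p(1)+\delta_0,\qquad\Delta(x,t,h)=\bar F(x,t,h)-\bar F(x,t-h,h).$$
Let $\kappa_0=\iota/16$, $1+2c_2=2^{\kappa_0}$ and $h_0=\delta_0^{4/\kappa_0}$. We prove that for $0<h\le h_0^{1/2}$ and $|x|,|t|\le\frac14+h^{1/4}$,
\begin{equation}\label{ind}
G(x,t,h)\ge h^{\kappa_0},\qquad\Delta_2(x,t,h)\ge\tfrac\theta2|\Delta_1(x,t,h)|-c_2G(x,t,2h).
\end{equation}
For $h\ge h_0$ this follows from Step~1 with $N_0=8/\kappa_0+6$, because then $|\bar F-(0,p(1))|\le\delta_0^2$.

The second inequality in \eqref{ind} compares an interval with its earlier and later halves. When $G_{\rm whole}>0$, it implies
\begin{equation}\label{halves}
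G_{\rm whole}\le2^{\kappa_0}G_{\rm late},\qquad G_{\rm early}\le2^{\kappa_0}\min\{G_{\rm whole},G_{\rm late}\}.
\end{equation}
Let $h<h_0$, and assume \eqref{ind} for all lengths in $[2h,h_0^{1/2}]$. By \eqref{halves}, only the second inequality needs proof at length $h$. Move the point in question to the origin and write $G_0=G(0,0,2h)$. Then $h^{\kappa_0}\le G_0\le C\delta_0$. All points used below lie within $Ch^{1/2}$ of the origin, so the induction hypothesis applies to them.

\emph{Step 3: the values on the axis.} Subdivide $\{0\}\times[-2^{J+1}h,0]$ dyadically. Let $M_i$ be the largest value of $G$ on the cells of length $2^{i+1}h$. By \eqref{halves}, the latest such cell has $G\le2^{i\kappa_0}G_0$. Every other cell is an earlier half of its parent, or is immediately followed by such a half. Hence
$$M_i\le\max\{2^{i\kappa_0}G_0,\ 2^{2\kappa_0}M_{i+1}\},\qquad\text{and so}\qquad M_i\le2^{3J\kappa_0}G_0 .$$
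By \eqref{ind}, the values of $\bar F_1$ on a cell of length $2^{i+1}h$ and on its parent differ by at most $CM_{i+1}$. Put $F^\circ=(\bar F_1(0,0,2h),\,p(1)-\delta_0)$. Summing over the $J$ generations gives
\begin{equation}\label{axis}
|\bar F(0,t,2h)-F^\circ|\le CG_0(T/h)^{\iota/4}\qquad\text{at grid points with }t\ge-T,\ T\ge h .
\end{equation}
By \eqref{gap}, $F^\circ$ is within $C\delta_0$ of $(0,p(1))$. So it is the flux of a state within $C\delta_0$ of $(1,0)$. We take this as the reference state, scaling its density to $1$ by Remark~\ref{sym}. The standing assumptions of this section, including \eqref{low}, then hold.

\emph{Step 4: descent through the cones.} Define
$$\delta(T)=KG_0(T/h)^{\iota/4},$$
with a constant $K\ge1$ so large that \eqref{axis} implies \eqref{vert}. Define $T^*$ by $\delta(T^*)=\delta_0^{1/4}$. The bounds on $G_0$ give $h/\delta_0\le T^*\le h^{3/4}$. There is also a unique $T_*\in(h,T^*)$ with $h=\delta(T_*)^{1+\iota}T_*$.

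For $T_*\le T\le T^*$ and $\delta=\delta(T)$, both pairs in \eqref{two} have the form $(T',\delta(T'))$, with $LT\le T'\le h^{1/2}$ and $h^{\kappa_0}\le\delta(T')\le\delta_0^{1/5}$. For these pairs, all parts of $\mathbf H$ except \eqref{energy} are now verified.

Suppose first that $T'\ge T^*$. By \eqref{gap} and \eqref{low}, the integral of $e$ over $\{|x|\le Cs,\ -s<t<0\}$ is at most $C\delta_0s^2$ for $s\ge2h$. Use the energy inequality for the first term of $\cE$, and $|\nabla\psi_\delta|\le C/(\delta|t|)$ for the second. With $\delta=\delta(T')\ge\delta_0^{1/4}$ this gives
$$\cE(T',\delta)\le C(\delta_0T'+h)/\delta\le\delta^2T' .$$
Lemma~\ref{step} now gives \eqref{energy} for all $T\in[T_*,T^*]$, by induction over the intervals $[L^{-i-1}T^*,L^{-i}T^*]$.

Apply Lemma~\ref{conc} at $T_*$. There $\delta=KG_0\delta^{-(1+\iota)\iota/4}$, so
$$C\delta^{1+\iota}\le CKG_0\delta^{\iota/2}\le c_2G_0$$
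for small $\delta_0$. Since $c_+\ge\theta/2$ and $c_-\le-\theta/2$, this proves \eqref{ind} at length $h$.

Thus \eqref{ind} holds successively on $[h_0/2,h_0]$, $[h_0/4,h_0/2]$, and so on. Letting $h\to0$ gives $F_2\ge p(1)-\delta_0$ a.e.\ in $(-\frac14,\frac14)^2$, and \eqref{gap} completes the proof.
\end{proof}

\section{Proof of the main result}
Constants may now depend on the solution. By Remark~\ref{sym} we may assume $M=M_0$. The centred mass $\mathfrak m=\int_{-\infty}^x\rho\,dx'-M/2$ is Lipschitz and satisfies $\mathfrak m_t+u\mathfrak m_x=0$. Since $u$ is bounded, $\rho(\cdot,t)$ has compact support. Define the particle label $\bar y(x,t)\in[-1,1]$ by $\int_0^{\bar y}\bar n=\mathfrak m$, and put
$$\eps_0(t)=((1+t)a(t))^{-1/2}\asymp(1+t)^{-(1-\nu)/2}.$$
We first bound the solution in the self-similar scaling. We then prove decay of its relative energy, and finally apply Theorem~\ref{local}.

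\begin{lemma}\label{bar}
For large $t$, the support of $\rho$ lies in $|x|\le C(1+t)^\beta$, and
\begin{equation}\label{upper}
\sigma+|u|\le C(1+t)^{-\theta\beta}\big(\sqrt{1-\bar y^2}+\eps_0\big)\quad\text{a.e.}
\end{equation}
\end{lemma}

\begin{proof}
For constants $K,\Lambda\ge1$, define $b_0(t)$, $B(t)$ and $\hat y(\mathfrak m,t)$ by
$$b_0=(1+K\eps_0^{2N+2})^{-1},\qquad b_0B^{1+1/\theta}=\Lambda a\eps_0,\qquad\int_0^{\hat y}\bar n=b_0\mathfrak m .$$
Put $\hat h=1-\hat y^2$, $\hat\sigma=B\hat h^{1/2}$, $\hat\rho=\hat\sigma^{1/\theta}$ and $\hat u=\theta\Lambda\eps_0B\hat y$. As functions of $(\mathfrak m,t)$ they satisfy
$$a\hat u=-\theta\hat\rho\hat\sigma\hat\sigma_{\mathfrak m},\qquad\hat\rho\hat u_{\mathfrak m}=\theta\Lambda^2a\eps_0^2=\frac{\theta\Lambda^2}{1+t},\qquad\hat\rho|\hat\sigma_{\mathfrak m}|\le\Lambda a\eps_0\hat h^{-1/2}.$$
Since $\int_{|y|}^1\bar n\asymp(1-y^2)^{N+1}$,
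\begin{equation}\label{hhat}
\hat h^{N+1}\asymp(1-b_0)+(1-\bar y^2)^{N+1}.
\end{equation}
Also $|b_0'|\le(N+1)b_0(1-b_0)/(1+t)$, so $|\hat y_t|\le C_\gamma\hat h/(1+t)$. Consequently
$$|\hat\sigma_t|+|\hat u_t|\le C_\gamma\hat\sigma/(1+t)\qquad\text{whenever }\Lambda\eps_0\le\hat h^{1/2},$$
where $C_\gamma$ depends only on $\gamma$. Fix $\Lambda$ with $\theta^2\Lambda^2\ge C_\gamma+1$. By \eqref{hhat}, $\Lambda\eps_0\hat h^{-1/2}$ is as small as we wish for $t\ge t_1$, if $t_1$ and $K$ are large.

Apply Lemma~\ref{max} to $\phi=|\xi-\hat u|-\hat\sigma$ on an arbitrary bounded time interval starting at $t_1$. As $K\to\infty$, $\hat\sigma-|\hat u|\to\infty$ uniformly on $[t_1,t_1+1]$. So the initial condition holds for large $K$. With $\varsigma=\operatorname{sign}(\xi-\hat u)$, condition \eqref{touch} gives
$$\xi-u=\varsigma\sigma+O(\epsilon),\qquad u-\hat u=\varsigma(\hat\sigma-\sigma)+O(\epsilon),\qquad\sigma\le\hat\sigma+\epsilon .$$
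Now $\cL\mathfrak m=\theta\rho(\xi-u)$, and $0\le\theta(\hat\rho\hat\sigma-\rho\sigma)\le(1+\theta)\hat\rho(\hat\sigma-\sigma)$ when $\sigma\le\hat\sigma$. Therefore, up to $O(\epsilon)$,
\begin{align*}
\cL\phi&=-a(\hat\sigma-\sigma)-\varsigma(a\hat u+\hat u_t)-\hat\sigma_t-\theta\rho\sigma(\hat u_{\mathfrak m}+\varsigma\hat\sigma_{\mathfrak m})\\
&\le-(\hat\sigma-\sigma)\big[a-(1+\theta)\hat\rho(\hat u_{\mathfrak m}+|\hat\sigma_{\mathfrak m}|)\big]-\frac{(\theta^2\Lambda^2-C_\gamma)\hat\sigma}{1+t}\le-\frac{\hat\sigma}{1+t}.
\end{align*}
Hence $\sigma+|u-\hat u|\le\hat\sigma$ in the gas. This gives \eqref{upper}, because $B\asymp(1+t)^{-\theta\beta}$.

On a bounded time interval, choose $\epsilon>0$ so small that $1-\bar y^2\le\eps_0^2$ wherever $M/2-\mathfrak m\le\epsilon$. There $|u|\le C(1+t)^{\beta-1}$ by \eqref{upper}. So $Y_0=\min\{M/2-\mathfrak m,\epsilon\}$ satisfies $\partial_tY_0+C(1+t)^{\beta-1}\partial_xY_0\le0$. This bounds the right end of the support. The left end is treated in the same way.
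\end{proof}

Next we choose the reference flow of \cite{LIU}. Let $x_c=M^{-1}\int x\rho\,dx$. Then $x_c''+ax_c'=0$, so $x_c$ is bounded and $x_c'$ decays faster than any power. Let $b$ solve
$$b''+ab'=\theta b^{-\gamma},\qquad(b,b')(t_1)=(R,R')(t_1),$$
with $t_1$ large. The function $g=ab^\gamma b'/\theta$ satisfies $g(t_1)=1$ and
$$(b^{\gamma+1})'=g\,(R^{\gamma+1})',\qquad g'+a(g-1)=\frac{g}{1+t}\big(\gamma\beta g(R/b)^{\gamma+1}-\nu\big).$$
As long as $\frac12\le g\le2$, the last expression is $O((1+t)^{-1})$. Comparison with $\pm C\eps_0^2$ then gives $|g-1|\le C\eps_0^2$, so this bound holds for all $t\ge t_1$. Integrating, we obtain
\begin{equation}\label{bR}
|b/R-1|+|b'/R'-1|\le C(1+t)^{-k_*}.
\end{equation}
Since $\gamma\beta>\nu$, the same comparison gives $g-1\ge c\eps_0^2$ for large $t$. For $\nu>0$ it follows that
\begin{equation}\label{bRlow}
b/R-1\ge c(1+t)^{\nu-1}\quad\text{for large }t.
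\end{equation}

Introduce the variables
$$x=x_c+by,\qquad\rho=n/b,\qquad u=x_c'+b'y+b^{-\theta}v,\qquad\xi=x_c'+b'y+b^{-\theta}\zeta,$$
$$d\tau=b^{-1-\theta}dt,\qquad\frac1\eps=b^{1+\theta}\Big(a+(1-\theta)\frac{b'}b\Big),\qquad ds=\eps\,d\tau .$$
Then $\rho\,dx=n\,dy$ and
$$b^{1+\theta}\cL=\partial_\tau+(\theta\zeta+(1-\theta)v)\partial_y-(\theta y+v/\eps)\partial_\zeta .$$
By \eqref{kin}, $(n,v)$ is an entropy solution in $(y,\tau)$ with force $-\theta y-v/\eps$. The pair $(\bar n,0)$ is a steady state. Moreover
$$\eps\asymp\eps_0\asymp b^\theta R',\qquad|\eps_s|\le C\eps,\qquad s=(\beta/\theta+o(1))\log(1+t).$$
By Lemma~\ref{bar}, in the gas
\begin{equation}\label{bound}
|y|\le C,\qquad n^\theta+|v|\le C\big(\sqrt{1-\bar y^2}+\eps\big).
\end{equation}

Write $\tilde n=\bar n(\bar y)$, $\tilde p=p(\tilde n)$, $Y=y-\bar y$, and $\varrho=n/\tilde n$, with $\varrho=0$ in vacuum. Define
$$Z(s)=\sup_{|\bar y|<1}|Y|,\qquad E(s)=\int\Big(\frac{nv^2}2+\frac{p(n)-\tilde p-p'(\tilde n)(n-\tilde n)}{\gamma-1}+\frac{\theta nY^2}2\Big)dy .$$

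\begin{lemma}\label{decay}
As $t\to\infty$ outside a null set, $Z\to0$ and $E\le(1+t)^{-2(1+\nu)+o(1)}$.
\end{lemma}

\begin{proof}
\emph{Step 1: a Lyapunov functional.} The label is an absolutely continuous function of $\mathfrak m$. Hence $\bar y\in W^{1,1}_{\rm loc}$, with $\bar y_y=\varrho$ and $\bar y_\tau+v\bar y_y=0$, and it may be used in test functions. We have $\tilde p_y=-\theta n\bar y$. It follows that $E$ differs by a constant from the total energy $\int(\frac12nv^2+\frac{p(n)}{\gamma-1}+\frac\theta2ny^2)\,dy$. So $E_s\le-\eps^{-2}\int nv^2$.

Put $P=(p(n)-\tilde p)(\varrho-1)$, which by convexity dominates the middle term of $E$. Testing the momentum equation with $Y$ gives
$$\frac d{ds}\int\Big(\frac{nY^2}2+\eps nYv\Big)dy=\int\big(nv^2-P-\theta nY^2+\eps_snYv\big)\,dy .$$
Define
$$H=\int\Big(\frac{nY^2}2+\eps nYv\Big)dy+2\eps^2E,\qquad\mathcal P=\int(nv^2+P+\theta nY^2)\,dy\ge E .$$
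Then
\begin{equation}\label{lyap}
H_s\le-(1-C\eps)\mathcal P,\qquad0\le H\le\tfrac12\int nY^2\,dy+C\eps\mathcal P,\qquad E(s+1)\le2H(s),
\end{equation}
where the last inequality uses the monotonicity of $E$. In particular $H$ and $E$ decay exponentially in $s$.

\emph{Step 2: $Z\to0$.} Fix a small $B>0$. Since $\bar y$ is monotone in $y$ and $\int nY^2\to0$, we have $Y\to0$ uniformly on $\{1-\bar y^2\ge cB^2\}$. By \eqref{bound}, $n^\theta+|v|\le B$ in the gas for $y\ge1$ and large $s$.

Fix $K$ with $(\theta+\frac14(1-\theta)^2)/K\le\theta/4$, and put $V=-\theta\eps(y-1/K)$. Let $\psi(y)$ rise linearly from $0$ to $1$ on $[1,1+B^2]$. For large $s_0$ consider
$$\phi=\tfrac K2\psi(y)(\zeta-V)^2+y-1-C'B^2-\tfrac\theta2(s_0-s),\qquad s_0-C'<s<s_0 .$$
For a large constant $C'$, we have $\phi<0$ on $\cK$ near the initial time, and $\phi>0$ on $\cK$ implies $y>1+B^2$. At such points
$$b^{1+\theta}\cL\phi=V+\tfrac\theta2\eps+(1-\theta)(v-V)-\frac K\eps(\zeta-V)(v-V)+O(B^2\eps).$$
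Condition \eqref{touch} gives $(\zeta-V)^2\ge(|v-V|+n^\theta)^2-2\epsilon/K$. Together with $|\zeta-v|\le n^\theta$, this implies $(\zeta-V)(v-V)\ge(v-V)^2-\epsilon/K$. Thus
$$b^{1+\theta}\cL\phi\le\eps(-\theta/4+CB^2)+\epsilon/\eps<0$$
for small $\epsilon$. By Lemma~\ref{max}, the support eventually lies in $y\le1+CB^2$, and likewise in $y\ge-1-CB^2$. Monotonicity of $\bar y$ now gives $\limsup Z\le CB^2$. As $B$ is arbitrary, $Z\to0$.

\emph{Step 3: the rate.} Since $\int nY\,dy=0$, the function $Q=\int_y^\infty nY\,dy'$ satisfies $|Q|\le CZ\tilde p$ and $\int nY^2=\int Q(1-\varrho)\,dy$. As functions of $\mathfrak m$ we have $Q_{\mathfrak m}=-Y$ and $\tilde p_{\mathfrak m\mathfrak m}=-\theta/\tilde n$. Expanding $\int(Q_{\mathfrak m}-Q\tilde p_{\mathfrak m}/\tilde p)^2d\mathfrak m\ge0$ gives
$$\theta\int\frac{Q^2\varrho}{\tilde p}\,dy\le\int nY^2dy .$$
For small $|k|$ and all $\varrho\ge0$,
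$$(\varrho^\gamma-1)(\varrho-1)\ge k(1-\varrho)-(1+C|k|)\frac{k^2\varrho}{4\gamma}.$$
For $|\varrho-1|\ge|k|$ this follows from $|\varrho^\gamma-1|\ge|\varrho-1|$. Otherwise it follows from Taylor's formula and Young's inequality. Take $k=2\gamma\theta Q/\tilde p$, multiply by $\tilde p$ and integrate. We obtain
$$\int P\,dy\ge\gamma\theta(1-CZ)\int nY^2dy .$$
Hence \eqref{lyap} gives $H_s\le-(2\theta(\gamma+1)-o(1))H$, and the bound on $E$ follows.
\end{proof}

The exponent $N_0$ in Theorem~\ref{local} is large. To retain a good rate, we first approximate the solution by classical solutions to arbitrarily high order.

\begin{lemma}\label{int}
For every $\vartheta\in(0,1)$ and $\epsilon>0$, and for all large $t$,
\begin{equation}\label{point}
|n-\bar n|+|v|\le C(1+t)^{-\frac{3+5\nu}4+\epsilon}\qquad\text{a.e.\ in }|y|\le\vartheta .
\end{equation}
\end{lemma}

\begin{proof}
Fix $(y_0,\tau_0)$ with $|y_0|\le\vartheta$ and $\tau_0$ large. Put $\eps_*=\eps(\tau_0)$ and $T=\eps_*^{-1/20}$. Use the variables $X=(y-y_0)/\eps_*$ and $t'=(\tau-\tau_0)/\eps_*$ on $|X|\le T^3$, $|t'|\le CT$. Then $U=(n,nv)$ is a bounded entropy solution with force
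$$-\eps_*\theta y-a_*(t')v,\qquad a_*=1+O(\eps_*),\qquad a_*'=O(\eps_*^2).$$
Since $Z\to0$, $\tilde n$ is bounded below in this region. Hence $|\tilde n-\bar n(y)|^2\le CY^2\le C(nY^2+|n-\tilde n|^2)$. Lemma~\ref{decay} gives, for a.e.\ $t'$,
\begin{equation}\label{L2}
\|U-(\bar n,0)\|_{L^2(|X|\le T^3)}\le C(E/\eps_*)^{1/2}\le(1+t)^{-\frac{3+5\nu}4+o(1)}\le C\eps_* .
\end{equation}

We use two standard facts. First, fix $k\ge3$ and cut off the force $-\eps_*\theta y$ smoothly outside $|X|\le T^3$. Data within $C\eps_*^{1/2}$ of $U_0=(\bar n(y_0),0)$ in $H^k(\R)$ then generate a classical solution $\hat U=(\hat n,\hat n\hat v)$ that stays within $C\eps_*^{1/2}$ of $U_0$ for a time $CT$. Indeed, the system is symmetric hyperbolic in $(\hat n^\theta,\hat v)$ with dissipative damping, so the $H^k$ norm $A$ of the perturbation obeys $A'\le CA^2+C\eps_*T^{3/2}$ \cite[Chapter~2]{MAJ}. Second, the relative energy $\hat e\asymp|U-\hat U|^2$ satisfies
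\begin{equation}\label{rel}
\hat e_{t'}+\hat q_X\le-a_*n(v-\hat v)^2+C\eps_*^{1/2}\hat e,\qquad|\hat q|\le C\hat e,
\end{equation}
on $|X|\le T^3$ \cite[Chapter~5]{DAF}.

Let $J_i=\{|X|\le4^{-i}T^3\}$. Suppose that $t_i'$ is a Lebesgue time of $U$, and that there is a function $U_i$ with
$$\|U_i-U_0\|_{H^k}\le C_i\eps_*^{1/2},\qquad\|U(t_i')-U_i\|_{L^2(J_i)}\le d_i:=C_i\eps_*^{1/2}T^{-i/2}.$$
For $i=0$ this holds by \eqref{L2}. We prove it for $i+1$ at some time in $(t_i',t_i'+T)$.

Let $W=(U(t_i')-U_i)1_{J_i}$, and let $W^1$ be its mollification at unit scale. Let $\hat U$ start from $U_i+W^1$ at time $t_i'$. By \eqref{rel}, on $\frac12J_i$ and for a time $CT$,
\begin{equation}\label{stab}
\|U-\hat U\|_{L^\infty_{t'}L^2_X}^2+\iint n(v-\hat v)^2\le Cd_i^2 .
\end{equation}
The function $W-W^1$ has a primitive of $L^2$ norm at most $Cd_i$. So on $\frac12J_i$ there is $\mathcal Y$ with
$$\mathcal Y_X=n-\hat n,\qquad\mathcal Y_{t'}=\hat n\hat v-nv,\qquad\|\mathcal Y(t_i')\|_{L^2}\le Cd_i,\qquad\|\mathcal Y(t')\|_{L^2}\le CTd_i .$$
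With $\mathcal F=F_2(U)-F_2(\hat U)$ it satisfies
$$\mathcal Y_{t't'}+a_*\mathcal Y_{t'}=\mathcal F_X+\eps_*\theta y\,\mathcal Y_X .$$
Since $\hat v=O(\eps_*^{1/2})$ and $\hat n\ge c$,
$$\mathcal Y_X\mathcal F-\mathcal Y_{t'}^2\ge c\,\mathcal Y_X^2-Cn(v-\hat v)^2 .$$
Test the equation on $(t_i',t_i'+T)$ with $\psi(X)\mathcal Y$. Here $\psi\ge0$ is supported in $\frac12J_i$, equals $1$ on $J_{i+1}$, and has $|\psi_X|\le CT^{-3}$. The terms containing $\psi_X$, $\eps_*$ or $a_*'$ are $O(d_i^2)$. The quantity $\int\psi(\frac12a_*\mathcal Y^2+\mathcal Y\mathcal Y_{t'})$ is at most $Cd_i^2$ initially, and at least $-Cd_i^2$ at the end. With \eqref{stab} we get
$$\int_{t_i'}^{t_i'+T}\|U-\hat U\|_{L^2(J_{i+1})}^2\,dt'\le Cd_i^2 .$$
This gives the claim, with $U_{i+1}=\hat U(t_{i+1}')$ at a suitable time.

Given $N_1$, perform $40N_1$ such steps, starting at a time in $(-CT,-(40N_1+1)T)$. By \eqref{stab} we obtain a classical solution $\hat U$ on $(-2,2)^2$, bounded in $C^1$ and in $L^\infty_{t'}H^k_X$, with
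$$\|U-\hat U\|_{L^\infty_{t'}L^2_X}\le C\eps_*^{N_1}.$$
On every square of side $\eps_*^{N_1}$, the mean square deviation of $U$ from the central value of $\hat U$ is at most $C\eps_*^{N_1}$. After rescaling the square to unit size, the force obeys the same bound. Theorem~\ref{local} and Remark~\ref{sym} give
$$|n-\hat n|+|v-\hat v|\le C\eps_*^{N_1/N_0}\qquad\text{a.e.\ in }(-1,1)^2 .$$
Finally, interpolation with the $H^k$ bound gives
$$\|\hat U-(\bar n,0)\|_{L^\infty(-1,1)}\le C\|\hat U-(\bar n,0)\|_{L^2(-1,1)}^{1-1/(2k)}.$$
Use \eqref{L2} and take $k$ and $N_1$ large. This proves \eqref{point} almost everywhere. It then holds at every large time by weak continuity, since the bounds on $n$ and on $v$ are convex constraints on $(n,nv)$.
\end{proof}

We now prove Theorem~\ref{main}. By \eqref{bR}, the region $|x|\le\vartheta R$ eventually lies in $|y|\le\frac12(1+\vartheta)$. Since $\frac{3+5\nu}4>\beta\ge k_*$, Lemma~\ref{int} gives there
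\begin{equation}\label{expand}
\rho=\frac1b\,\bar n\Big(\frac{x-x_c}b\Big)\big(1+o((1+t)^{-k_*})\big).
\end{equation}
It also gives
$$\frac{|u-x_c'-b'y|}{R'}\le\frac{C|v|}\eps\le C(1+t)^{-\frac{1+7\nu}4+\epsilon}\le C(1+t)^{-1/5}.$$
Together with \eqref{bR} and $x_c/R=O((1+t)^{-\beta})$, these estimates prove \eqref{rate}.

On $|y|\ge\vartheta$, \eqref{bound} and $Z\to0$ give $n\le C(1-\vartheta)^N+o(1)$, with $C$ independent of $\vartheta$. The profile $\bar n$ obeys the same bound. Combine this with Lemma~\ref{int} and let $\vartheta\to1$. Then $\|n-\bar n\|_{L^\infty(\R)}\to0$. Since $\bar n$ is uniformly continuous, $b/R\to1$ and $x_c/R\to0$, this is \eqref{unif}.

It remains to check optimality. Suppose $\beta\le1-\nu$, and translate the data so that $\lim x_c\ne0$. By \eqref{expand}, the odd part of $\rho/\bar\rho-1$ near $x=\vartheta R/2$ is of exact order $(1+t)^{-\beta}$. Suppose instead $\beta>1-\nu$, so that $\nu>0$. By \eqref{expand} and \eqref{bRlow}, every solution satisfies $\rho/\bar\rho-1\le-c(1+t)^{\nu-1}$ on $|x|\le1$ for large $t$. The proof of Theorem~\ref{main} is complete.\hfill$\square$

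\end{document}
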